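\documentclass[11pt]{article}

\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\bo}{\mathbf{o}}

\begin{document}

\title{A local form of C\u{a}lug\u{a}reanu's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
C\u{a}lug\u{a}reanu's theorem divides the linking number of a closed ribbon into twist, which is local, and writhe, which is not. We show that the long-range part of the writhe is a knot invariant. For a closed curve of length $L$ and any distance $r$, the writhe plus twice the knot signature is the integral along the curve of a density determined by what lies within distance $r$, with an error of at most a universal constant times $L/r$. No bound on thickness or curvature is needed, and the density does not depend on the directions in which the strands run. In particular, the writhe of an unknotted curve has a local formula. The order of the error is the best possible, and the signature term cannot be omitted. As an application, we show that a long unknotted lattice ribbon divides its link between twist and writhe in definite proportions, whereas one that is free to knot retains no twist per unit length.

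\medskip
\noindent\textbf{Keywords:} Ribbon, Writhe, Twist, Knot signature, Curve framing, Supercoiling
\end{abstract}

\section{Introduction}\label{sec:int}

A closed ribbon can accommodate the linking of its edges by turning about its axis, or by coiling that axis in space. The balance between the two is expressed by C\u{a}lug\u{a}reanu's theorem (C\u{a}lug\u{a}reanu 1961; White 1969; Fuller 1971),
\begin{equation}
   Lk = Tw + Wr. \label{eq:cwf}
\end{equation}
The twist $Tw$ is the integral of a rate of rotation, which can be measured at each point separately. The writhe $Wr$ is Gauss's double integral over pairs of points of the axis, however far apart. Dennis \& Hannay (2005) expressed the contrast by identifying twist with the local crossings of the ribbon edges and writhe with the nonlocal ones, both averaged over viewing directions. They also constructed a natural framing with $Lk=0$, whose value at each point depends on the view of the entire curve from there.

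The nonlocality of writhe is a principal difficulty in the theory of supercoiled molecules. Fuller's (1978) single integral gives the writhe only modulo 2, and its use in the statistical mechanics of DNA (Bouchiat \& M\'ezard 2000) has been much debated (Rossetto \& Maggs 2003; Neukirch \& Starostin 2008). As Samuel \textit{et al.} (2006) emphasize, such an integral cannot reproduce the jump in writhe when two strands pass through each other. That objection is met by letting the integrand depend on all strands within some distance $r$ \emph{in space}, which is what `local' will mean here. A more serious one remains. On polygons with $n$ edges in the cubic lattice, every local integral is $O(n)$, whereas the writhe can be of order $n^{4/3}$ (compare Cantarella \textit{et al.} 2001).

It turns out that this excess is accounted for by a classical invariant, the signature $\sigma$ (normalised to be $-2$ for the right-handed trefoil). Our main result is the following. \emph{There is a universal constant $C$, and for each $r>0$ a rule assigning a density $\omega_r$ to the points of a curve, such that every polygonal or piecewise analytic knot or link $\A$, of total length $L$, satisfies}
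\begin{equation}
   \Big|\, Wr + 2\sigma - \int_{\A} \rd s\, \omega_r \,\Big| \le \frac{CL}{r}. \label{eq:main}
\end{equation}
\emph{The density at a point depends only on the part of $\A$ within distance $r$ of it, regarded as an unoriented set. It is invariant under rigid motions and changes sign under reflections.} Here $s$ is arclength. Equation (\ref{eq:cwf}) thus becomes
\begin{equation}
   Lk + 2\sigma = Tw + \int_{\A} \rd s\, \omega_r + O(L/r), \label{eq:localcwf}
\end{equation}
with topological invariants on the left and local integrals on the right. For an unknot $\sigma=0$, so its writhe per unit length can be found, to within $C/r$, by inspecting balls of radius $r$. One need not even know which way the strands run, although every term of Gauss's integral depends on this. Our second result is that no rule of range $r$ can improve on the order $L/r$, even for unknots.

Relations between signature and writhe-like quantities have been found before. Gambaudo \& Ghys (2001) showed that the asymptotic signature of long orbits of an ergodic volume-preserving flow is proportional to its helicity. Davies \textit{et al.} (2024) showed that twice the signature of a hyperbolic knot differs from a slope on its cusp by an amount bounded in terms of volume and injectivity radius. Like them, we rely on the signature formula of Gordon \& Litherland (1978). A correlation between writhe and signature has also been observed numerically in tight knots (see Klotz 2026). In these results the difference between the two quantities is an error term. Equation (\ref{eq:main}) evaluates the difference, and so has content when the signature vanishes.

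The idea of the proof can be seen in a closed two-ply rope with an even number $k$ of right-handed crossings. If the two strands run the same way, the crossing signs add up to $k$ and the signature is $1-k$. If they run oppositely, these numbers are $-k$ and $1$. In both cases the crossing sum plus twice the signature is $2-k$. In general, the combination $Wr+2\sigma$ ignores orientation, and changes by a bounded amount when two strands are reconnected. We therefore cut space into cubes and reconnect, in pairs, the strands passing through each face. Since orientations need not match, at most one strand per face survives, however large the original flux. The curve falls apart into a small link in each cube and a sparse remainder, which is dealt with by repeating the construction at larger scales.

This argument is given in the next section. It uses three properties of $Wr+2\sigma$, which are derived from known facts about link diagrams in section \ref{sec:formalism}. Section \ref{sec:framing} gives the local counterpart of the writhe framing and shows that equation (\ref{eq:main}) cannot be improved.

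The result bears directly on supercoiling, as we describe in section \ref{sec:super}. A torque applied to an unknotted ring acts, to any desired accuracy per unit length, as an interaction of finite range. If the ring may change its knot type, the long-range part of the writhe takes over, and the free energy per unit length is independent of the imposed link.

\section{Local closures, reconnections, and a proof of the local formula}\label{sec:proof}

A \emph{link} will mean a finite union of disjoint simple closed curves, each made of finitely many regular real-analytic arcs (analytic up to and including their ends). Corners are allowed, but cusps are not. For almost every unit vector $\bo$, the projection of an oriented link $\A$ along $\bo$ is a diagram with finitely many transverse crossings. We write $w_{\bo}(\A)$ for the sum of their signs, including crossings between different components. The writhe is the average of $w_{\bo}$ over $\bo$ (Fuller 1971; Dennis \& Hannay 2005). Define
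\begin{equation}
   Q(\A) = Wr(\A) + 2\sigma(\A), \label{eq:qdef}
\end{equation}
with $Q=0$ for the empty link. The letter $C$ denotes universal constants, not always the same.

Two kinds of \emph{move} between links will be used. In a \emph{triangle move}, a solid triangle meets the link in exactly one of its sides, and this side is replaced by the other two. In a \emph{reconnection}, a solid planar convex quadrilateral meets the link in exactly two opposite sides, and these are replaced by the other two. A reconnection need not respect orientations. The following properties are proved in section \ref{sec:formalism}.
\begin{enumerate}
\item[(i)] $Q$ is independent of the orientations of the components. It is invariant under rigid motions and scaling, and odd under reflections. If a sphere separates a link into two parts, $Q$ is the sum of its values on the parts.
\item[(ii)] $|Q|$ is at most the average over $\bo$ of the unsigned number of crossings. In particular, $|Q|\le m^2$ for a link made of $m$ straight segments.
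\item[(iii)] A move changes $Q$ by at most 38.
\end{enumerate}

A \emph{grid} of side $\rho$ is a division of space into cubes of that side by three families of parallel planes, together with an orthonormal frame along its axes. If $\square$ is a cube, $k\square$ denotes the concentric cube $k$ times as large. The grid is \emph{generic} for $\A$ if $\A$ misses the edges of the cubes, and meets their faces transversally, away from its own corners, in finitely many \emph{wall points}. We write $N$ for the number of these.

Angle brackets will denote the average over grids of side $\rho$, with the frame uniform in $O(3)$ and the offset uniform in a cube. Almost every grid is generic, by Sard's theorem. An element of length $\rd s$ at angle $\theta$ to one of the axes crosses the perpendicular planes $|\cos\theta|\,\rd s/\rho$ times on average. Since $|\cos\theta|$ has mean $1/2$,
\begin{equation}
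   \langle N\rangle = \frac{3L}{2\rho}. \label{eq:crofton}
\end{equation}

For each cube of a generic grid, we complete $\A\cap\square$ to a link $\A_\square$, its \emph{local closure}. In each face, list the wall points in lexicographic order of their coordinates, and join the first to the second, the third to the fourth, and so on, by straight segments. These segments are disjoint and contain no other wall points, because the path through all the points in this order is simple. If a point is left over, call the face \emph{odd}, and join that point by a straight segment to the centre of the corresponding face of $3\square$.

The link crosses the boundary of $\square$ an even number of times, so the number of odd faces is even. We finish by joining the face centres just used, in pairs, by disjoint polygonal arcs on the surface of $3\square$. One such system of arcs is fixed once and for all, in the coordinates of the cube, for each even set of faces. The local closure is thus determined by the grid and the unoriented set $\A\cap\square$, and $Q(\A_\square)$ is defined by property (i).

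We claim that, for every generic grid,
\begin{equation}
   \Big|\, Q(\A) - \sum_{\square} Q(\A_\square) \Big| \le CN. \label{eq:grid}
\end{equation}
The proof has four steps.

\emph{First, the cubes are moved apart.} For $0\le t\le 4$, translate the cube with centre $\mathbf{c}$, together with its contents, by $t\mathbf{c}$. Each wall point splits into two copies, which we join by a \emph{connector}, a segment of length $t\rho$ perpendicular to the face. This gives a link $\A_t$ with $\A_0=\A$.

Fix a generic viewing direction $\bo$. At a wall point, the projected tangent of $\A$ and the projected direction of the connector are not opposite, so they have positive components along some common direction in the projection plane. The projection of the connector and the short arcs adjoining it is monotone in that direction, and has no self-crossing. For small $t$, therefore, $\A_t$ has the same diagram as $\A$ up to planar isotopy. For $t>0$ the family $\A_t$ is an isotopy in which no tangent direction changes. It preserves $\sigma$, and it preserves $w_{\bo}$, which is the linking number of the link with its small translate along $\bo$ (equation (\ref{eq:push})). Hence $Q(\A_4)=Q(\A)$. For the next two steps, $\square$ denotes a cube in its new position. The enlarged cubes $5\square$ then form a grid.

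\emph{Second, the connectors are removed in pairs.} Between two neighbouring cubes is a box which meets the link only in parallel connectors. Each pair of wall points joined in the definition of the local closure gives two connectors, which are opposite sides of a rectangle. These rectangles are disjoint and meet no other connectors. Reconnecting across all of them takes at most $N/2$ moves. It inserts exactly the segments required for the local closures in both faces, and leaves one connector for each odd face.

\emph{Third, the local closures are detached.} Let $\mathbf{p}\mathbf{p}'$ be a remaining connector between $\square$ and $\square'$, and let $\mathbf{a},\mathbf{a}'$ be the centres of the facing faces of $3\square$ and $3\square'$. At most two triangle moves, in the box between the cubes, replace the connector by the path $\mathbf{p}\mathbf{a}\mathbf{a}'\mathbf{p}'$. After this, the link meets the shell between $3\square$ and $4\square$ only in radial segments through the centres of the odd faces.

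Extend each of the fixed arcs on $3\square$ radially across this shell. The result is a strip made of a bounded number of planar trapezia, which meets the link exactly in its two ends. Different strips are disjoint. Push one end of each strip across all but the last trapezium, by two triangle moves for each, and reconnect across the last. This replaces the two ends by the fixed arc on $3\square$ and its enlarged copy on $4\square$. There are at most $N$ odd faces, so this step takes at most $CN$ moves.

The link now consists of a translate of each $\A_\square$, lying in $3\square$, and a \emph{residual link} $\R$. The latter is made of the arcs on the cubes $4\square$ and the axial segments between them. The boundaries of the cubes $\frac72\square$ separate these pieces, so properties (i) and (iii) give
\begin{equation}
   \Big|\, Q(\A) - \sum_{\square} Q(\A_\square) - Q(\R) \Big| \le CN. \label{eq:split}
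\end{equation}

\emph{Fourth, the residual link is estimated.} Call a link \emph{$(a,m)$-sparse} if it is a union of straight segments which can be distributed among at most $m$ closed cubes of some grid, with each segment lying in its cube and at most $a$ segments to a cube. Every cube $5\square$ visited by $\R$ has at least two odd faces, and each face belongs to two cubes, so at most $N$ cubes are visited. Thus $\R$ is $(a_0,N)$-sparse, where $a_0$ is a universal integer. We show that every $(a,m)$-sparse link $\mathcal{S}$ satisfies
\begin{equation}
   |Q(\mathcal{S})| \le C_a\, m, \label{eq:sparse}
\end{equation}
with $C_a$ depending only on the positive integer $a$.

Scale the cubes containing $\mathcal{S}$ to have unit side, so that its length is at most $2am$. By equation (\ref{eq:crofton}), some generic grid of side $6a$ has at most $m/2$ wall points. At most $8m$ cubes of this coarser grid meet $\mathcal{S}$. The local closure in each has a number of segments bounded in terms of $a$, so its $Q$ is similarly bounded, by property (ii). Equation (\ref{eq:split}), applied to $\mathcal{S}$, gives
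\[
   |Q(\mathcal{S})| \le B_a\, m + |Q(\mathcal{S}')|,
\]
where $B_a$ depends only on $a$ and the new residual link $\mathcal{S}'$ is $(a_0,\lfloor m/2\rfloor)$-sparse. Repeating this until the residual link is empty, we find
\[
   |Q(\mathcal{S})| \le B_a\, m + B_{a_0}\big(m/2+m/4+\cdots\big) = (B_a+B_{a_0})\,m .
\]
This proves equation (\ref{eq:sparse}). In particular $|Q(\R)|\le CN$, and the claim (\ref{eq:grid}) follows from equation (\ref{eq:split}).

It remains to remove the dependence on the grid. Take $\rho=r/6$, write $\ell(\square)$ for the length of $\A\cap3\square$, and define, at a point $\mathbf{x}$ of $\A$,
\begin{equation}
   \omega_r(\mathbf{x}) = \bigg\langle \sum_{\square\,:\ \mathbf{x}\in 3\square} \frac{Q(\A_\square)}{\ell(\square)} \bigg\rangle, \label{eq:omega}
\end{equation}
omitting cubes which miss $\A$. For given $\A$ and $r$, the quantity averaged is bounded. Indeed, $\ell(\square)$ is at least the smaller of $\rho$ and the length of the shortest component. Also, a piecewise analytic link has a uniformly bounded number of isolated intersections with any plane, and of crossings in any generic projection. The crossing numbers of the local closures are therefore bounded, and property (ii) applies.

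The diameter of $3\square$ is $3\sqrt3\,\rho<r$, so $\omega_r(\mathbf{x})$ depends only on the unoriented part of $\A$ within distance $r$ of $\mathbf{x}$. Its symmetries follow from property (i) and the symmetry of the average. Exchanging the integral and the average,
\[
   \int_{\A}\rd s\,\omega_r = \Big\langle \sum_\square Q(\A_\square) \Big\rangle .
\]
Averaging equation (\ref{eq:grid}) and using equation (\ref{eq:crofton}) now gives equation (\ref{eq:main}).

\section{Formalism for writhe and signature}\label{sec:formalism}

This section recalls the facts about diagrams on which properties (i)--(iii) rest, and derives those properties. It also shows how $Q(\A_\square)$ may be computed without choosing orientations.

For generic $\bo$ and sufficiently small $\varepsilon>0$, a link is disjoint from its translate by $\varepsilon\bo$, and
\begin{equation}
   w_{\bo}(\A) = Lk(\A,\A+\varepsilon\bo). \label{eq:push}
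\end{equation}
The right-hand side is unchanged by any deformation of the link, or of $\bo$, during which no tangent becomes parallel to $\bo$ and no corner projects to a cusp.

A diagram divides the plane into regions, to each of which we assign a real variable. At a crossing $c$, let $x_c,x_c'$ be the variables of the two regions swept out when the upper strand is turned anticlockwise onto the lower one. Let $y_c,y_c'$ be those of the other two. The quadratic form
\begin{equation}
   G = \sum_c \big[ (y_c-y_c')^2 - (x_c-x_c')^2 \big] \label{eq:form}
\end{equation}
does not involve the orientation. Its signature is the number of its positive eigenvalues minus the number of negative ones, and
\begin{equation}
   \operatorname{sig} G = w_{\bo}(\A) + 2\sigma(\A). \label{eq:gl}
\end{equation}

This is a known consequence of the theorem of Gordon \& Litherland (1978), which may be stated as follows. Colour the regions of a connected diagram black and white, as on a chessboard. The terms of $G$ involving white regions make up the Goeritz form. Then $\sigma$ is the signature of the Goeritz form, minus the sum of the signs of those crossings at which the orientation-respecting smoothing joins the black regions.

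Apply this to both colourings and add. The two Goeritz forms have direct sum $G$, and each crossing appears in exactly one of the two corrections, which gives equation (\ref{eq:gl}). For a disconnected diagram, both sides are sums over its connected pieces, because the form of a piece is unchanged when a constant is added to all its variables. The identity is the classical case of a conjecture of Kashaev, in which form it was proved by Cimasoni \& Ferretti (2024). The independence of orientation goes back to Murasugi (1970).

Thus $Q$ is the average of $\operatorname{sig}G$ over viewing directions, and is independent of orientations. Its behaviour under rigid motions, scaling and reflections is that of $Wr$ and $\sigma$. If a sphere separates a link into two parts, their signatures add, and the crossings between them contribute twice their linking number, which is zero. This proves property (i). A diagram with $k$ crossings gives $k$ positive and $k$ negative squares in equation (\ref{eq:form}), so $|\operatorname{sig}G|\le k$. This proves property (ii).

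For property (iii), consider first a move across a triangle $\Delta$. The signature is unchanged, and $\A'=\A+\partial\Delta$ as oriented cycles. For generic $\bo$ and small $\varepsilon$, the union of the two links is disjoint from its translate by $\varepsilon\bo$. Equation (\ref{eq:push}) and bilinearity give
\begin{equation}
   w_{\bo}(\A')-w_{\bo}(\A) = Lk(\partial\Delta,\A'+\varepsilon\bo) + Lk(\partial\Delta,\A-\varepsilon\bo). \label{eq:triangle}
\end{equation}
Each term counts the intersections of a translated link with $\Delta$. The translated sides of $\Delta$ lie off its plane, so only short initial portions of the two adjoining arcs can contribute. Along each of these, by analyticity, the height above the plane is either strictly monotone or identically zero. Each therefore contributes at most one intersection to each term, and $\operatorname{sig}G$ changes by at most 4.

Next consider smoothing one crossing of a diagram, in either of the two ways. Two opposite regions are joined, which restricts $G$ to a subspace of codimension at most one and changes its signature by at most 1. On this subspace the term belonging to the crossing is, up to sign, a single square. Deleting it changes the signature by at most 2. The two smoothings of a crossing therefore have values of $\operatorname{sig}G$ differing by at most 6.

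Finally, suppose a reconnection replaces the sides $\mathbf{ab}$, $\mathbf{cd}$ of a quadrilateral by $\mathbf{bc}$, $\mathbf{da}$. Let $\mathbf{a}'\mathbf{b}'\mathbf{c}'\mathbf{d}'$ be the quadrilateral shrunk by a large integer factor about a generic interior point $\mathbf{p}$. In the first link, replace $\mathbf{ab}$ by $\mathbf{a}\mathbf{a}'\mathbf{b}'\mathbf{b}$ and $\mathbf{cd}$ by $\mathbf{c}\mathbf{c}'\mathbf{d}'\mathbf{d}$, using four triangle moves. Do the same to $\mathbf{bc}$ and $\mathbf{da}$ in the second link. The resulting links differ only in the small quadrilateral. For generic $\bo$, and a large enough factor, nothing else projects near $\mathbf{p}$, so their diagrams are the two smoothings of a diagram with one extra crossing there. Hence $\operatorname{sig}G$ changes by at most $8\times4+6=38$ in all. Averaging over $\bo$ proves property (iii), and completes the proof of equation (\ref{eq:main}).

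\section{The local framing}\label{sec:framing}

The writhe framing of Dennis \& Hannay (2005) twists so as to cancel the writhe exactly, using information from the whole curve. On an analytic knot, define instead the \emph{local framing} of range $r$ by giving it twist $-\omega_r+\delta/L$ per unit length. The constant $\delta$, with $|\delta|\le1/2$, is chosen to make the ribbon close. By equations (\ref{eq:cwf}) and (\ref{eq:main}), its linking number satisfies
\begin{equation}
   |Lk+2\sigma| \le CL/r + 1/2 . \label{eq:framing}
\end{equation}
On an unknot it is therefore a zero framing, up to $O(1/r)$ turns per unit length and the closing correction. On other knots it is close to the framing with linking number $-2\sigma$. We now show that both the error and the signature term are unavoidable.

By a \emph{rule of range $r$} we mean any translation-invariant way of assigning an integrable density to oriented curves, whose value at a point depends only on the curve within distance $r$. It may use the orientation, and need not be invariant under rotations. \emph{For every rule of range $r$ there are arbitrarily long unknotted polygons on which the integral of the density differs from the writhe by at least $L/(102\,r)$.}

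To see this, write $\mathrm{E,W,N,S,U,D}$ for unit steps east, west, north, south, up and down, and let $\mathcal{P}_m$ be the lattice polygon
\begin{equation}
   \big(\mathrm{EUEEDE}\ \ \mathrm{NWWSSEEEN}\ \ \mathrm{EDEEUE}\big)^m\ \mathrm{N}^2\,\mathrm{W}^{9m}\,\mathrm{S}^2, \label{eq:word}
\end{equation}
which has $30m+4$ steps. In each repetition the polygon makes an upward arch, curls round to pass beneath it, and then makes a downward arch which crosses nothing. Seen from any generic direction close to the vertical, it is a circle with $m$ curls of the same sign, so it is unknotted.

For a lattice polygon, equation (\ref{eq:push}) shows that $w_{\bo}$ is constant on each open octant of directions (Lacher \& Sumners 1991). Every octant contains nearly vertical directions, so $|Wr(\mathcal{P}_m)|=m$. The reflection of $\mathcal{P}_m$ in a horizontal plane has the opposite writhe. However, reflection merely exchanges the words $\mathrm{EUEEDE}$ and $\mathrm{EDEEUE}$, so each ordered pair of consecutive steps occurs equally often in the two polygons.

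Enlarge both polygons by the factor $3r$. The integral of a density of range $r$ over the two half-edges at a vertex now depends only on the pair of steps there. The rule therefore gives the same total for both, and errs by at least $m$ on one of them. Their length is $3r(30m+4)\le102\,rm$, as required.

The need for the signature is shown by densely linked bundles, of the kind used by Cantarella \textit{et al.} (1998) and Diao \& Ernst (1998). A link with $n$ edges in the unit lattice is $(12,n)$-sparse, so equation (\ref{eq:sparse}) gives
\begin{equation}
   |Wr+2\sigma|\le Cn . \label{eq:lattice}
\end{equation}
For integers $1\le i,j\le k$, take the two families of squares
\[
   \{z=j,\ \max(|x|,|y|)=k+i\}, \qquad \{y=j,\ \max(|x-2k|,|z|)=k+i\}.
\]
They are disjoint and have $O(k^3)$ edges in all. With suitable orientations, two squares have linking number 1 if they belong to different families, and 0 otherwise. Each square is planar, so $Wr=2k^4$, and equation (\ref{eq:lattice}) gives $\sigma=-k^4+O(k^3)$.

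The $2k^2$ squares can be joined into a tree by unit lattice edges. Make a band sum along each of these edges, with a half twist where needed to respect orientations. There are only finitely many local pictures, so after enlargement by a fixed factor all the bands can be drawn in the lattice. An oriented band sum changes $\sigma$ by at most 1 (Murasugi 1965). Using equation (\ref{eq:lattice}) again, we obtain a single lattice polygon with
\begin{equation}
   n=O(k^3), \qquad \sigma=-k^4+O(k^3), \qquad Wr=2k^4+O(k^3). \label{eq:fat}
\end{equation}
Any rule of fixed range gives a total of $O(n)$ on lattice polygons, since an edge has only finitely many possible surroundings. Hence equation (\ref{eq:main}) fails, for every choice of density, if $2\sigma$ is omitted or replaced by any other multiple of $\sigma$.

\section{Supercoiling with and without knots}\label{sec:super}

Consider a ribbon whose axis is a self-avoiding polygon with $n$ edges in the cubic lattice ($n$ even), with an imposed link of $\lambda$ per edge. Following equation (\ref{eq:cwf}), its twist is $Tw=\lambda n-Wr$. With the usual quadratic twisting energy, the partition function is
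\begin{equation}
   Z_n(\lambda) = \sum \exp\big(-\beta\,Tw^2/n\big), \label{eq:z}
\end{equation}
where $\beta>0$ and polygons are counted up to translation. Related models have been studied numerically by Dagrosa \textit{et al.} (2015). The sum may run over unknotted polygons, or over all polygons if strands can pass through each other.

For unknots, equations (\ref{eq:main}) and (\ref{eq:lattice}) show that replacing $Wr$ by the integral of $\omega_r$, with $r\ge1$, changes $n^{-1}\log Z_n$ by at most $C\beta(1+|\lambda|)/r$, uniformly in $n$. At constant torque $\tau$, where the weight is $\exp(\tau\,Wr)$, the change is at most $C|\tau|/r$. The writhe may thus be treated locally at every degree of supercoiling. The restriction of the sum to unknots is still a nonlocal condition, and the following statement shows that it cannot be dropped.

\emph{For unknotted polygons, $n^{-1}\log Z_n(\lambda)$ converges, and $Wr/n$ converges in probability to a constant $x(\lambda)$ with $|x(\lambda)|\le C$. In particular, the limiting twist per edge has magnitude at least $|\lambda|-C$. For unrestricted polygons, $n^{-1}\log Z_n(\lambda)$ converges to a limit independent of $\lambda$, and $Tw/n$ converges in probability to zero for every $\lambda$.}

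The proof uses the standard concatenation of polygons (Madras \& Slade 1993). Choose an edge in the rightmost lattice plane met by one polygon, and an edge in the leftmost plane met by another. Make them parallel by a quarter turn of the second polygon if necessary, place them one unit apart, and reconnect. For given lengths this operation is at most two-to-one. It produces the connected sum, under which $\sigma$ is additive, so by properties (i) and (iii) writhes add up to a bounded error.

Let $u_n(x,\delta)$ be the number of unknotted polygons with $|Wr/n-x|<\delta$, and put
\begin{equation}
   S(x)=\inf_{\delta>0}\ \limsup_{n\to\infty}\ n^{-1}\log u_n(x,\delta). \label{eq:entropy}
\end{equation}
Fix a large even $m$. Concatenate $q=\lfloor n/m\rfloor-1$ polygons counted by $u_m(x,\delta/2)$, and a rectangle to make up the length. For large $n$, this gives $u_n(x,\delta)\ge(u_m(x,\delta/2)/2)^q$, so the upper limit in equation (\ref{eq:entropy}) may be replaced by the lower limit. Concatenating two polygons of equal length then gives $S((x+y)/2)\ge(S(x)+S(y))/2$. Since $S$ is upper semicontinuous by definition, it is concave.

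Moreover $S\le\log6$, and rectangles show that $S(0)\ge0$. By equation (\ref{eq:lattice}), $Wr/n$ is confined to an interval $[-C,C]$. Covering this interval by finitely many small ones, we obtain
\begin{equation}
   \lim_{n\to\infty} n^{-1}\log Z_n(\lambda)=\max_{|x|\le C}\big[S(x)-\beta(\lambda-x)^2\big]. \label{eq:free}
\end{equation}
The expression in brackets is strictly concave where it is finite, so it has a unique maximum point $x(\lambda)$. The same covering shows that values of $Wr/n$ outside any neighbourhood of $x(\lambda)$ have exponentially small probability. This proves the statement for unknots.

The number $p_n$ of all polygons is $\mu^{n+o(n)}$ for some constant $\mu$, again by concatenation. The writhes of polygons with $m$ edges lie in $[-m^2,m^2]$, so at least $p_m/(2m^2)$ of them have writhe in one unit interval. Concatenating one of these with the mirror image of another gives $\mu^{2m-o(m)}$ polygons with $2m$ edges and bounded writhe.

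By equation (\ref{eq:fat}) and its mirror image, for fixed $\lambda$ there is a polygon with $O(n^{3/4})$ edges and writhe $\lambda n+O(n^{3/4})$. Attach it to each of the polygons just constructed, choosing $m$ and adding a small rectangle so that the total length is $n$. This produces $\mu^{n-o(n)}$ polygons with $Tw=O(n^{3/4})$, and so $Z_n(\lambda)\ge\mu^{n-o(n)}$. Since also $Z_n(\lambda)\le p_n$, the limit of $n^{-1}\log Z_n(\lambda)$ is $\log\mu$ for every $\lambda$. Finally, for any $\varepsilon>0$, polygons with $|Tw|\ge\varepsilon n$ contribute at most $p_n\exp(-\beta\varepsilon^2n)$, an exponentially small fraction of the total. This proves the statement for unrestricted polygons.

\section*{References}

\begin{list}{}{\leftmargin=1.5em \itemindent=-1.5em \itemsep=0pt}
\item Bouchiat, C. \& M\'ezard, M. 2000 Elastic rod model of a supercoiled DNA molecule. \textit{Eur. Phys. J.} E \textbf{2}, 377--402.
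\item C\u{a}lug\u{a}reanu, G. 1961 Sur les classes d'isotopie des n\oe uds tridimensionnels et leurs invariants. \textit{Czech. Math. J.} \textbf{11}, 588--625.
\item Cantarella, J., DeTurck, D. \& Gluck, H. 2001 Upper bounds for the writhing of knots and the helicity of vector fields. In \textit{Knots, braids, and mapping class groups}, pp. 1--21. American Mathematical Society.
\item Cantarella, J., Kusner, R. B. \& Sullivan, J. M. 1998 Tight knot values deviate from linear relations. \textit{Nature} \textbf{392}, 237--238.
\item Cimasoni, D. \& Ferretti, L. 2024 On the Kashaev signature conjecture. \textit{Fund. Math.} \textbf{266}, 275--287.
\item Dagrosa, E., Owczarek, A. L. \& Prellberg, T. 2015 Writhe induced phase transition in unknotted self-avoiding polygons. arXiv:1510.07558.
\item Davies, A., Juh\'asz, A., Lackenby, M. \& Tomasev, N. 2024 The signature and cusp geometry of hyperbolic knots. \textit{Geom. Topol.} \textbf{28}, 2313--2343.
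\item Dennis, M. R. \& Hannay, J. H. 2005 Geometry of C\u{a}lug\u{a}reanu's theorem. \textit{Proc. R. Soc.} A \textbf{461}, 3245--3254.
\item Diao, Y. \& Ernst, C. 1998 The complexity of lattice knots. \textit{Topology Appl.} \textbf{90}, 1--9.
\item Fuller, F. B. 1971 The writhing number of a space curve. \textit{Proc. Natl Acad. Sci. USA} \textbf{68}, 815--819.
\item Fuller, F. B. 1978 Decomposition of the linking number of a closed ribbon: a problem from molecular biology. \textit{Proc. Natl Acad. Sci. USA} \textbf{75}, 3557--3561.
\item Gambaudo, J.-M. \& Ghys, \'E. 2001 Signature asymptotique d'un champ de vecteurs en dimension 3. \textit{Duke Math. J.} \textbf{106}, 41--79.
\item Gordon, C. McA. \& Litherland, R. A. 1978 On the signature of a link. \textit{Invent. Math.} \textbf{47}, 53--69.
\item Klotz, A. R. 2026 Tight bounds for tight links: ropelength of $T(Q,Q)$ torus links. arXiv:2603.02416.
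\item Lacher, R. C. \& Sumners, D. W. 1991 Data structures and algorithms for computation of topological invariants of entanglements: link, twist and writhe. In \textit{Computer simulation of polymers} (ed. R. J. Roe), pp. 365--373. Prentice Hall.
\item Madras, N. \& Slade, G. 1993 \textit{The self-avoiding walk}. Birkh\"auser.
\item Murasugi, K. 1965 On a certain numerical invariant of link types. \textit{Trans. Am. Math. Soc.} \textbf{117}, 387--422.
\item Murasugi, K. 1970 On the signature of links. \textit{Topology} \textbf{9}, 283--298.
\item Neukirch, S. \& Starostin, E. L. 2008 Writhe formulas and antipodal points in plectonemic DNA configurations. \textit{Phys. Rev.} E \textbf{78}, 041912.
\item Rossetto, V. \& Maggs, A. C. 2003 Writhing geometry of open DNA. \textit{J. Chem. Phys.} \textbf{118}, 9864--9874.
\item Samuel, J., Sinha, S. \& Ghosh, A. 2006 DNA elasticity: topology of self-avoidance. \textit{J. Phys.: Condens. Matter} \textbf{18}, S253--S268.
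\item White, J. H. 1969 Self-linking and the Gauss integral in higher dimensions. \textit{Am. J. Math.} \textbf{91}, 693--728.
\end{list}

\end{document}
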